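\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sp}{\mathbb S^{p-1}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\T}{^\top}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}

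\title{\huge The Computational Price of Debiasing Linear Regressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
With an unknown design covariance, a $\frac1{\sqrt n}$-confidence interval for a given coefficient of an $s$-sparse linear model requires $n\gtrsim s^2\log^2p$ observations. We show that if the intervals only have to be valid for most of the nonzero coefficients, this barrier is computational rather than statistical. We give an algorithm which debiases all coordinates jointly and succeeds as soon as $n\gg s\log^2p$, and we prove that this sample size is optimal. The algorithm also applies to least squares under an arbitrary convex constraint. Our main result is that, under the planted clique conjecture, every polynomial time method needs $n\ge s^{2-o(1)}$, even for Gaussian designs with condition number at most four. More generally, we consider intervals whose coverage is correct on average over every set of $m$ coefficients. We determine their minimax length up to constants, and their best length in polynomial time up to a logarithmic factor, which disappears for large $m$. The two lengths can differ by a power of $n$. Between these extremes our algorithm trades running time for accuracy, and we match the entire trade-off by an unconditional lower bound against low-degree polynomials.
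\end{abstract}

\section{Introduction}

In high-dimensional linear regression, inference seems to need far more data than estimation. If the design is well conditioned, the LASSO estimates an $s$-sparse vector in $\RR^p$ consistently from $n\gg s\log p$ observations. The debiased LASSO of \cite{ZZ,vdG,JM14} turns this estimate into confidence intervals of length $O(1/\sqrt n)$, but it asks for $n\gg s^2\log^2p$. Yi and Neykov \cite{YN} extended debiasing to convex constraints and to a large family of penalties, and the same squaring appears there. If $w$ is the Gaussian complexity of the relevant tangent cone, estimation needs $w^2=o(n)$, whereas their intervals need $w^2=o(\sqrt n)$. They asked whether the latter condition is necessary.

For one prespecified coefficient of a sparse vector the answer is known. When the covariance is unknown, Cai and Guo \cite{CG} proved that the minimax length is of order $n^{-1/2}+s\log p/n$; see also \cite{RSZZ,JM18}. Results beyond this barrier have therefore relied on information about the design. If the covariance is known, or its inverse is sparse enough, debiasing works at nearly the sample size needed for estimation \cite{JM13,JM18,BZ22}. With a known covariance it even works in the proportional regime, for most coordinates or on average over the coordinates \cite{BZ23,CMW}.

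The lower bound of \cite{CG} spoils a single coefficient. A practitioner, however, usually reports intervals for many coefficients, and debiasing methods are routinely judged by their average coverage over the active set, as in the simulations of \cite{vdG}. The lower bound does not say whether this average can be correct when $s\gg\sqrt n$ and nothing is known about the covariance beyond its conditioning. This is the question we study.

The answer involves computation. Gaps between what is statistically and computationally possible are familiar in sparse principal component analysis \cite{BR,DKWB}, submatrix detection \cite{MW} and sparse canonical correlation analysis \cite{GMZ}. For sparse regression, \cite{BDT,KKMR} give evidence that efficient prediction can need $s^2$ observations, but their designs are ill conditioned. Closest to us is the work of Xie and Huang \cite{XH}, who test one contrast with a general loading vector under an unknown covariance, and give evidence of computational barriers through low-degree polynomials and sparse canonical correlations. Our targets are the individual coefficients. Polynomial time methods are optimal for estimating the whole vector in $\ell_2$, and also for inference on any one of its coordinates. We find that a gap nevertheless opens between these two tasks.

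In this paper we first show that the barrier can be crossed. We debias all signed sums of at most $L$ coordinates with one common matrix, which divides the average remainder by $\sqrt L$ and takes time $p^{O(L)}$. We then show that the cost in time cannot be avoided. Under the ordinary planted clique conjecture, once $s\ge n^{1/2+\epsilon}$, no polynomial time method has intervals on the active set that are shorter in order than those obtained from the error bound of the LASSO with no debiasing at all. The idea behind both results is simple. Confounding that is too weak to be seen at one coordinate becomes visible when $L$ affected coordinates are added together, but finding those coordinates is a planted clique problem.

\subsection{Notation and Definitions}

We write $\|\cdot\|$ for the Euclidean norm, $\mathbb B_q^p$ for the unit $\ell_q$ ball, $\Sp$ for the unit sphere, $[p]=\{1,\dots,p\}$, and $\one_J$ for the indicator vector of a set $J$. The Gaussian complexity of $T\subset\RR^p$ is $w(T)=\EE\sup_{u\in T}\langle g,u\rangle$, where $g\sim N(0,I_p)$, and $\overline w(T)$ denotes a known upper bound on it. The tangent cone of a convex set $K$ at $v$ is $\cT_K(v)=\{t(u-v):t\ge0,\,u\in K\}$. A standard Gaussian matrix has independent $N(0,1)$ entries. All limits are taken as $n,p\to\infty$. The positive constants $c,C$, and those hidden in $\lesssim$ and $\asymp$, depend only on quantities that are declared fixed.

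\subsection{Problem Formulation}

We observe $n$ independent copies of
\begin{equation}\label{model}
Y_i=X_i\T\beta^*+\varepsilon_i,
\end{equation}
where $X_i\in\RR^p$ is centered with unknown covariance $\Sigma$, and $\varepsilon_i\sim N(0,\sigma^2)$ is independent of $X_i$. Let $X\in\RR^{n\times p}$ and $Y\in\RR^n$ collect the data, and put $\hat\Sigma=X\T X/n$. Our optimality results concern the class
\[
\cP=\Big\{X_i\sim N(0,\Sigma),\quad \tfrac12I\preceq\Sigma\preceq2I,\quad \|\beta^*\|_0\le s,\quad \tfrac12\le\sigma\le1\Big\}.
\]
Whenever we work with $\cP$, we assume that
\begin{equation}\label{regime}
4\le s\le p^{1/2-\eta},\qquad k:=s\log p\le c_0n,
\end{equation}
where $\eta\in(0,1/2)$ is fixed and $c_0$ is a small absolute constant. This is the regime of \cite{CG}.

\begin{definition}\label{def:acc}
Let $1\le m\le s$. A possibly randomized estimator $\hat\beta$ is \emph{$(m,h)$-accurate} if
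\[
\frac1m\sum_{j\in J}\PP\big(|\hat\beta_j-\beta_j^*|>h\big)\le\frac1{10}
\quad\text{for every law in $\cP$ and every $J\subset[p]$ with $|J|=m$.}
\]
The infimum of all $h$ for which such an estimator exists is denoted by $h^*(m)$.
\end{definition}

The estimator is not told the set $J$. Accuracy implies that the intervals $\hat\beta_j\pm h$ have coverage at least $90\%$ at all but at most $m-1$ coordinates. Conversely, $95\%$ coverage at all but $m/20$ coordinates implies accuracy. The case $m=1$ is the problem of \cite{CG}, and the case $m=s$ corresponds to average coverage over the active set (Remark \ref{rem:support}). For $1\le L\le m$ put
\[
\psi(m,L)=\min\bigg\{\frac{s\log p}{n\sqrt L},\ \sqrt{\frac{s\log p}{nm}}\bigg\}.
\]
Our results on the attainable half-length $h$ are as follows.
\begin{center}
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{lll}
\hline
Running time & Order of $h$ & Lower bound\\ \hline
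unrestricted & $\frac1{\sqrt n}+\frac{s\log p}{n\sqrt m}$ & minimax (Theorem \ref{thm:minimax})\\
$(np^L)^{O(1)}$ & $\frac1{\sqrt n}+\psi(m,L)$ & polynomials of degree $\eta L\log p$ (Theorem \ref{thm:lowdeg})\\
polynomial & $\frac1{\sqrt n}+\psi(m,1)$ & planted clique (Theorem \ref{thm:pc})\\ \hline
\end{tabular}
\end{center}
The first two lower bounds match up to constants. The third is proved for $s\ge n^{1/2+\epsilon}$. It matches up to a constant when $m\ge n\log^2p/s$, and up to a factor $\log^{3/2}p$ otherwise. For example, take $s=n^{2/3}$ and $m=n^{1/3}\log^2p$, so that only a tiny fraction of the active set may be undercovered. Then the minimax length is of order $n^{-1/2}$, while the best polynomial time length is $n^{-1/3+o(1)}$.

\subsection{Paper Organization}

Section \ref{sec:algo} presents the algorithm. Section \ref{sec:dist} derives the distribution of its output, and treats convex constraints and sparse vectors. Section \ref{sec:pc} contains the main result, the lower bound for polynomial time methods. Section \ref{sec:lowdeg} gives the low-degree and minimax lower bounds, and Section \ref{sec:future} lists some open questions. The proofs are in the supplement.

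\section{The Joint Debiasing Algorithm}\label{sec:algo}

For $L\in[p]$, let
\[
\cU_L=\big\{x/\|x\|:\ x\in\{-1,0,1\}^p,\ 1\le\|x\|_0\le L\big\}.
\]
This is a family of at most $(3p)^L$ unit contrasts.

\begin{algo}[Debiasing all coordinates jointly]\label{algo}
The input is the data $(X,Y)$ and an integer $L\in[p]$.
\begin{enumerate}
\item Obtain a pilot estimate $v$ and a nonempty set $T\subset\mathbb B_2^p$ such that, with high probability, $\beta^*-v$ is a small nonnegative multiple of an element of $T$. The set $T$ and the bound $\overline w(T)$ must be deterministic or computed from a separate sample. Put $w_L=\overline w(T)+\sqrt{L\log p}$.
\item For a sufficiently large constant $C_0$, compute
\begin{equation}\label{program}
\hat M\in\argmin_{M\in\RR^{p\times p}}\ \max_{j\in[p]}\,(M\hat\Sigma M\T)_{jj}
\quad\text{subject to}\quad
\max_{x\in\cU_L}\sup_{u\in T}\big|x\T(M\hat\Sigma-I)u\big|\le\frac{C_0w_L}{\sqrt n},
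\end{equation}
with $\hat M=0$ if there is no feasible point. Return
\[
\hat\beta^d=v+n^{-1}\hat MX\T(Y-Xv),\qquad \hat\tau_j^2=(\hat M\hat\Sigma\hat M\T)_{jj}.
\]
\end{enumerate}
\end{algo}

\begin{remark}
For $L=1$ the constraint separates over the rows of $M$. It then becomes the constraint of Yi and Neykov \cite{YN}, which in turn builds on \cite{JM14}. For $L>1$ the rows are coupled, and no direction $u$ is allowed to bias $L$ of them by the full amount at once. Debiasing one prespecified group of coordinates jointly was considered in \cite{MZ}. Here a single matrix has to serve all groups, because we do not know which coordinates are at risk.
\end{remark}

\subsection{Feasibility of Step 2}

The additional constraints are nearly free in statistical terms, since $\Sigma^{-1}$ satisfies all of them.

\begin{lemma}\label{lem:feas}
Suppose that the eigenvalues of $\Sigma$ lie between fixed positive constants, and that the sub-Gaussian norm of $\Sigma^{-1/2}X_i$ is at most a fixed constant. If $w_L\le\sqrt n$, then conditionally on $T$, with probability at least $1-2/p$,
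\[
\max_{x\in\cU_L}\sup_{u\in T}\big|x\T(\Sigma^{-1}\hat\Sigma-I)u\big|\le\frac{Cw_L}{\sqrt n},
\qquad
\max_j\,(\Sigma^{-1}\hat\Sigma\Sigma^{-1})_{jj}\le C .
\]
\end{lemma}

From now on $C_0$ is twice the constant of Lemma \ref{lem:feas}.

\subsection{Solving the Optimization Problem}\label{sec:time}

Program \eqref{program} is convex. For each $x\in\cU_L$, checking the constraint and finding a separating hyperplane amounts to maximizing two linear functions over $T$. When $T$ is the spherical part of a tangent cone, this is done by the projections worked out in \cite{YN}. When $T=\sqrt s\,\mathbb B_1^p\cap\mathbb B_2^p$, it is done by sorting and soft thresholding.

Our proofs only use a feasible point with a bounded objective value. By Lemma \ref{lem:feas} and our choice of $C_0$, with high probability such points fill a ball of radius $p^{-O(1)}$ around $\Sigma^{-1}$. The ellipsoid method therefore finds one with $(np^L)^{O(1)}$ operations and maximizations over $T$.

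\section{Asymptotic Distribution and Confidence Intervals}\label{sec:dist}

\begin{theorem}\label{thm:decomp}
Under model \eqref{model} and the assumptions of Lemma \ref{lem:feas},
\[
\sqrt n(\hat\beta^d-\beta^*)=G+\Delta,\qquad G\mid X,T\sim N(0,\sigma^2\hat M\hat\Sigma\hat M\T).
\]
With probability at least $1-2/p$ we have $\max_j\hat\tau_j\le C$, and the following holds. If $\beta^*-v=tu$ with $u\in T$ and $0\le t\le R$, then
\begin{equation}\label{remainder}
\frac1{|J|}\sum_{j\in J}|\Delta_j|\le\frac{C_0\,R\,w_L}{\sqrt{\min\{|J|,L\}}}
\qquad\text{for all nonempty }J\subset[p].
\end{equation}
\end{theorem}

For a single coordinate, \eqref{remainder} is essentially the bound of \cite{YN}. The gain is the denominator.

\subsection{Convex Constrained Least Squares}

Suppose that $\beta^*$ lies in a known closed convex set $K$, and abbreviate $\overline w_K(u)=\overline w(\cT_K(u)\cap\Sp)$. We take step 1 from \cite{YN}. On a separate sample of size $n$, compute the least squares estimator $\tilde\beta$ over $K$, and let
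\[
v\in\argmin_{u\in K}\ \|\tilde\beta-u\|+\overline w_K(u)/\sqrt n,\qquad T=\cT_K(v)\cap\Sp .
\]

\begin{corollary}\label{cor:convex}
Let $X_i\sim N(0,\Sigma)$, and let $\sigma$ and the eigenvalues of $\Sigma$ lie between fixed positive constants. Take $v'\in K$ with $\overline w_K(v')\to\infty$, and put $k'=n\|v'-\beta^*\|^2+\overline w_K^2(v')$. Suppose that
\[
k'\log p=o(n),\qquad k'^2/n=o(L),\qquad L\log p=o(n).
\]
Then for any fixed $\alpha\in(0,1)$ and $\tau_0>0$,
\[
\max_{|J|\ge L}\ \frac1{|J|}\sum_{j\in J}\PP\bigg(|\hat\beta^d_j-\beta_j^*|>\frac{z_{\alpha/2}\,\sigma\max\{\hat\tau_j,\tau_0\}}{\sqrt n}\bigg)\le\alpha+o(1).
\]
\end{corollary}

The condition of \cite{YN} is $k'=o(\sqrt n)$, which is the case $L=1$. Corollary \ref{cor:convex} relaxes it to $k'=o(n/\log p)$, at the cost of slightly more than $k'^2/n$ exceptional coordinates. Here and below, $\sigma$ may be replaced by a consistent estimator.

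\subsection{Sparse Regression}

For the class $\cP$ no sample splitting is needed. Let $v$ be the LASSO with penalty $C\sqrt{\log p/n}$, let $T=\sqrt s\,\mathbb B_1^p\cap\mathbb B_2^p$, and take $\overline w(T)=\sqrt{2s\log(2p)}$.

\begin{theorem}\label{thm:sparse}
Assume \eqref{regime} and let $1\le L\le m\le s$.
\begin{enumerate}
\item[(a)] For large $n$ there is an estimator with running time $(np^L)^{O(1)}$ which is $(m,h)$-accurate for $h=C\{n^{-1/2}+\psi(m,L)\}$. It is $\hat\beta^d$ if the first term in $\psi$ is the smaller one, and the LASSO otherwise.
\item[(b)] If $k^2/n=o(L)$, then uniformly over $\cP$,
\[
\max_{|J|\ge L}\ \frac1{|J|}\sum_{j\in J}\ \sup_{t\in\RR}\bigg|\PP\bigg(\frac{\sqrt n(\hat\beta_j^d-\beta_j^*)}{\sigma\hat\tau_j}\le t\bigg)-\Phi(t)\bigg|\to0 .
\]
\end{enumerate}
\end{theorem}

Part (b) applies with $L=s$ whenever $s=o(n/\log^2p)$. Under this condition, all but a vanishing fraction of any $s$ debiased coefficients are asymptotically normal. The same sparsity condition was obtained in \cite{JM18} for a known covariance.

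\section{Lower Bounds for Polynomial Time Methods}\label{sec:pc}

To reach the length $1/\sqrt n$, Theorem \ref{thm:sparse} needs $L\gtrsim k^2/n$. Its running time is thus polynomial only up to the old barrier $k\asymp\sqrt n$. We now show that no other method does substantially better.

In the planted clique problem one observes a graph on $N$ vertices. Under the null, the edges are independent fair coins. Under the alternative, all edges inside a uniformly random set of $\kappa$ vertices are added.

\begin{conjecture}[Planted clique; see \cite{BB}]\label{conj}
If $\kappa=o(\sqrt N)$, then for every sequence of randomized polynomial time tests, the sum of the two error probabilities has a positive lower limit as $N\to\infty$.
\end{conjecture}

As in \cite{BBH}, algorithms may compute with real numbers and draw uniform and Gaussian variables at unit cost. See \cite{MW} for a discussion of discretization.

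\begin{theorem}\label{thm:pc}
Fix $\epsilon,A>0$. Assume \eqref{regime}, $s\ge n^{1/2+\epsilon}$, $p\le n^A$ and $1\le m\le s$. Let $\hat\beta$ be an $(m,h)$-accurate estimator which runs in polynomial time.
\begin{enumerate}
\item[(a)] Under Conjecture \ref{conj}, there is a constant $c=c(\eta)>0$ such that for all large $n$,
\[
h\ \ge\ c\,\min\bigg\{\frac{s}{n\sqrt{\log p}},\ \sqrt{\frac{s\log p}{nm}}\bigg\}.
\]
\item[(b)] Assume the conjecture only for cliques of size $\kappa\le N^{1/2-\Omega(1)}$, and let $s\le n^{1-\epsilon}$. Then
\[
h\ge n^{-o(1)}\min\Big\{s/n,\ \sqrt{s/(nm)}\Big\}.
\]
\end{enumerate}
\end{theorem}

Up to logarithms, the first term is the remainder of the usual debiased LASSO. The second term is what the $\ell_2$ error bound of the LASSO gives through Markov's inequality. The better of these two classical estimators is therefore essentially optimal in polynomial time for every $m$. Taking $m=s$ gives the following.

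\begin{corollary}\label{cor:gap}
Suppose that the assumptions of Theorem \ref{thm:pc}(a) hold with $m=s$, and that $s=o(n/\log^2p)$. Then there are intervals of length $O(1/\sqrt n)$ whose average coverage over every set of $s$ coefficients tends to the nominal level. Every polynomial time $(s,h)$-accurate estimator has $h\gtrsim\sqrt{\log p/n}$.
\end{corollary}

\begin{remark}\label{rem:support}
For $m=s$, all of our lower bounds remain true if accuracy is required only when $\beta^*$ has exactly $s$ nonzero entries and $J$ is its support.
\end{remark}

\begin{remark}\label{rem:ball}
Theorem \ref{thm:pc} remains true, for a suitable known radius $R_n$, if accuracy is required only when $\|\beta^*\|_1=R_n$. This is the constrained LASSO example of \cite{YN}, in which $w^2(\cT_K(\beta^*)\cap\Sp)\lesssim s\log p$. Hence no general polynomial time procedure can improve the exponent $1/2$ in their condition $w^2=o(\sqrt n)$, even if it only has to work for most coordinates. Corollary \ref{cor:convex} shows that a slower procedure can.
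\end{remark}

The gap also affects point estimation, in every $\ell_q$ norm strictly between $\ell_2$ and $\ell_\infty$.

\begin{corollary}\label{cor:lq}
Fix $q\in(2,\infty)$. Assume Conjecture \ref{conj}, and let $n,p,s$ be as in Theorem \ref{thm:pc}. If a polynomial time estimator satisfies $\PP(\|\hat\beta-\beta^*\|_q>\delta)\le1/20$ on $\cP$, then
\[
\delta\gtrsim(s/n)^{1-1/q}/\sqrt{\log p}.
\]
The error $C(k/n)^{1-1/q}$ is attained in polynomial time. Without a restriction on time, the error $C\{s^{1/q}\sqrt{\log p/n}+k/n\}$ is attained.
\end{corollary}

Let us describe the proof of Theorem \ref{thm:pc}. We turn a graph into a regression sample. Without a clique the sample is pure noise. With a clique, about $m$ covariates have nonzero coefficients and yet are uncorrelated with the response, because about $s$ weak confounders cancel their effect. An accurate estimator must expose these covariates, and so it detects the clique.

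The conversion of coins to Gaussians and the cloning of Gaussian matrices are taken from \cite{MW,BBH}. Two further steps are needed. First, the response has to be correlated with the confounders, whose location the reduction does not know. We place the vertices on columns of a noise matrix which happen to be correlated with the response (Lemma \ref{lem:mark}). Second, the standard steps lose logarithmic factors, and the whole gap in Corollary \ref{cor:gap} is only $\sqrt{\log p}$. We recover these factors by keeping only vertices of unusually high degree (Lemma \ref{lem:enrich}). Filtering by degrees was used in \cite{DGP} to find cliques of size of order $\sqrt N$; here it strengthens a reduction from smaller cliques.

\section{Low-Degree and Minimax Lower Bounds}\label{sec:lowdeg}

A planted clique can be found in quasi-polynomial time, so Conjecture \ref{conj} says nothing about larger running times. For these we use the low-degree method \cite{Hop,KWB}, in which polynomials of degree $d$ serve as a proxy for algorithms with running time $e^{O(d)}$. Let $P_0$ be the law of the sample when $\beta^*=0$, $\Sigma=I$ and $\sigma=1$.

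\begin{theorem}\label{thm:lowdeg}
Assume \eqref{regime} and let $1\le L\le m\le s$. For large $n$ there is a mixture $\bar P$ of laws of the sample from $\cP$ with the following properties.
\begin{enumerate}
\item[(a)] If $\hat\beta$ is $(m,h)$-accurate and $h\le c\,\psi(m,L)$, then one call to $\hat\beta$ on randomly permuted columns gives a test of $P_0$ against $\bar P$ whose two error probabilities sum to at most $1/2$.
\item[(b)] Every polynomial $f$ of degree at most $\eta L\log p$ in the entries of $(X,Y)$ satisfies
\[
|\EE_{\bar P}f-\EE_{P_0}f|\le Cp^{-\eta/2}\sqrt{\Var_{P_0}(f)} .
\]
If $L=m$, this holds for every $f\in L^2(P_0)$.
\end{enumerate}
\end{theorem}

The logarithm of the running time of Algorithm \ref{algo} is of order $L\log p$ when $p\ge n$, so the theorem matches its whole trade-off. It suggests that $\frac1{\sqrt n}$-intervals for most coefficients take time $\exp\{\Theta(s^2\log^3p/n)\}$. Up to logarithms, this is the exponent found in \cite{DKWB} for sparse principal components. Theorem \ref{thm:lowdeg} is unconditional, but its reading as a bound on running time is only evidence: general conjectures to this effect have counterexamples \cite{Mao}.

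The case $L=m$ applies to all tests, and yields the minimax length.

\begin{theorem}\label{thm:minimax}
Assume \eqref{regime}. Uniformly over $1\le m\le s$,
\[
h^*(m)\asymp\frac1{\sqrt n}+\frac{s\log p}{n\sqrt m}.
\]
In particular, $h^*(s)=O(1/\sqrt n)$ if and only if $s\log^2p=O(n)$.
\end{theorem}

Algorithm \ref{algo} with $L=s$ attains this rate for all $m$ at once.

\section{Future Work}\label{sec:future}

We have shown that the square-root barrier is statistical for about $s^2\log^2p/n$ coefficients and, under the planted clique conjecture, computational for the others. Several questions remain.

Our lower bounds assume $s\le p^{1/2-\eta}$. For denser vectors the confounders that we plant can be detected by quadratic statistics, so a different construction is needed.

Algorithm \ref{algo} keeps all variances bounded, but we have not shown that it attains the variance $\sigma^2(\Sigma^{-1})_{jj}$ at most of the active coordinates. It also requires an upper bound on $s$.

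Finally, Corollary \ref{cor:convex} holds for every convex set, whereas we proved hardness only for sparsity and the $\ell_1$ ball. It would be useful to know for which other sets a bound like \eqref{remainder} can be achieved quickly.

\newpage
\appendix
\begin{center}
{\Large Supplement to ``The Computational Price of Debiasing Linear Regressions''}
\end{center}

\section{Preliminaries for the Lower Bounds}

Throughout the supplement,
\[
m_0=\lceil m/4\rceil,\qquad s_0=\lfloor s/4\rfloor\ge s/8 .
\]
All lower bounds use one family of laws, which extends the construction of \cite{CG} from one target coefficient to many. Let $J,S\subset[p]$ be disjoint, with $m_0\le|J|<2m_0$ and $|S|=s_0$. Then $m/4\le|J|\le m$ and $|J|+|S|\le s$. Put $a=\one_J/\sqrt{|J|}$ and $b=\one_S/\sqrt{s_0}$. For $\rho,r\in[0,1/6]$ and $\xi\in\{0,\rho^2+r^2\}$, let $P(J,S,\rho,r,\xi)$ be the law of $n$ independent centered Gaussian vectors $(X_i,Y_i)$ with
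\[
\Sigma=I+\rho(ab\T+ba\T)+\xi\,bb\T,\qquad \EE X_iY_i=rb,\qquad \EE Y_i^2=1 .
\]
Since $\Sigma(b-\rho a)=(1+\xi-\rho^2)b$, this is model \eqref{model} with
\begin{equation}\label{masked}
\beta^*=\frac{r(b-\rho a)}{1+\xi-\rho^2},\qquad \sigma^2=1-\frac{r^2}{1+\xi-\rho^2}.
\end{equation}
Also $\|\Sigma-I\|_{\rm op}\le\rho+\xi<1/2$, so the law belongs to $\cP$. The covariates in $J$ are uncorrelated with the response, but $|\beta_j^*|\ge\rho r/(2\sqrt{|J|})$ for $j\in J$.

Given an estimator, we may permute the columns of $X$ uniformly at random, apply the estimator, and undo the permutation. We call the result \emph{symmetrized}. It is equivariant in distribution under permutations of the columns. Symmetrizing preserves accuracy, because $\cP$ is invariant under permutations.

\begin{lemma}\label{lem:test}
Let $\hat\beta$ be symmetrized and $(m,h)$-accurate. Under $P_0$ we have $\PP(|\hat\beta_j|>h)\le1/10$ for all $j$. If $h<\rho r/(4\sqrt{|J|})$, then under $P(J,S,\rho,r,\xi)$ we have $\PP(|\hat\beta_j|>h)\ge3/5$ for all $j\in J$.
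\end{lemma}

\begin{proof}
Under $P_0$ the probability does not depend on $j$, and the first claim follows from Definition \ref{def:acc}. Under $P(J,S,\rho,r,\xi)$, the probability of $\{|\hat\beta_j-\beta_j^*|>h\}$ is the same for all $j\in J$. Applying the definition to a superset of $J$ of size $m$ bounds it by $m/(10|J|)\le2/5$. Outside this event, $|\hat\beta_j|\ge|\beta^*_j|-h>h$.
\end{proof}

\section{Proofs from Sections \ref{sec:algo} and \ref{sec:dist}}

\begin{proof}[Proof of Lemma \ref{lem:feas}]
Let $\gamma(F)=\EE\sup_{z\in F}|\langle g,z\rangle|$. We use the matrix deviation inequality of \cite{LMPV}. If $\Gamma$ has $n$ independent isotropic rows of bounded sub-Gaussian norm and $F$ is bounded, then with probability at least $1-2e^{-t^2}$,
\[
\sup_{z\in F}\big|\|\Gamma z\|-\sqrt n\|z\|\big|\le C\Big(\gamma(F)+t\sup_{z\in F}\|z\|\Big).
\]
Take $\Gamma=X\Sigma^{-1/2}$, $t=\sqrt{\log p}$ and $F=\Sigma^{1/2}F_0$, where
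\[
F_0=\{\Sigma^{-1}x\pm u:\ x\in\cU_L,\ u\in T\cup\{0\}\}.
\]
The radius of $F$ is bounded. By the Sudakov--Fernique inequality,
$\gamma(\Sigma^{1/2}T)\le2w(\Sigma^{1/2}T)+C\lesssim w(T)+1$. The bound for a finite set gives $\gamma(\Sigma^{-1/2}\cU_L)\lesssim\sqrt{L\log p}$. Hence $\gamma(F)\lesssim w_L$.

Since $w_L\le\sqrt n$, it follows that $H(z)=z\T(\hat\Sigma-\Sigma)z$ satisfies $|H(z)|\lesssim w_L/\sqrt n$ on $F_0$. The first claim follows from the identity
\[
4\,x\T(\Sigma^{-1}\hat\Sigma-I)u=H(\Sigma^{-1}x+u)-H(\Sigma^{-1}x-u).
\]
For the second claim, take $u=0$ and let $x$ be a coordinate vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decomp}]
The decomposition holds with $G=\hat MX\T\varepsilon/\sqrt n$ and $\Delta=\sqrt n(\hat M\hat\Sigma-I)(\beta^*-v)$. The matrix $\hat M$ is determined by $(X,T)$, which is independent of $\varepsilon$. This gives the law of $G$.

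On the event of Lemma \ref{lem:feas}, the matrix $\Sigma^{-1}$ is feasible, so $\max_j\hat\tau_j\le C$. Suppose that $|J|\le L$, and let $x\in\cU_L$ have support $J$ and the signs of $\Delta$ on $J$. Then
\[
\sum_{j\in J}|\Delta_j|=\sqrt{|J|}\,x\T\Delta\le\sqrt{|J|}\,C_0Rw_L .
\]
If $|J|>L$, average this bound over the subsets of $J$ of size $L$.
\end{proof}

We will use \eqref{remainder} through Markov's inequality. If the left side of \eqref{remainder} is at most a number $\delta$ on an event $E$, then for all $t>0$,
\begin{equation}\label{markov}
\frac1{|J|}\sum_{j\in J}\PP(|\Delta_j|>t)\le\frac\delta t+\PP(E^c).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:convex}]
For a Gaussian design with bounded spectrum and $1\ll\overline w_K(v')\ll\sqrt n$, the constrained least squares estimator satisfies
\[
\|\tilde\beta-\beta^*\|\lesssim\|v'-\beta^*\|+\sigma\overline w_K(v')/\sqrt n\lesssim\sqrt{k'/n}
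\]
with probability $1-o(1)$; see \cite{Ney} and Section 4 of \cite{YN}. Comparing $v$ with $v'$ in the definition of $v$ then gives $\overline w_K(v)\lesssim\sqrt{k'}$ and $\|v-\beta^*\|\lesssim\sqrt{k'/n}$. Moreover $\beta^*-v\in\cT_K(v)$. Thus $w_L\le\sqrt n$ for large $n$, and \eqref{markov} holds for all $|J|\ge L$, with $\PP(E^c)=o(1)$ and
\[
\delta=C\Big(k'/\sqrt{nL}+\sqrt{k'\log p/n}\Big)=o(1).
\]
Take $t=\sqrt\delta$. If the $j$th interval fails and $|\Delta_j|\le t$, then $|G_j|>z_{\alpha/2}\sigma\max\{\hat\tau_j,\tau_0\}-t$. This has probability at most $2\{1-\Phi(z_{\alpha/2}-t/(\sigma\tau_0))\}=\alpha+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
By Theorems 7.13 and 7.16 of \cite{Wai}, if $c_0$ is small, then uniformly over $\cP$ the LASSO satisfies
\[
\|v-\beta^*\|\le C\sqrt{k/n},\qquad \|v-\beta^*\|_1\le4\sqrt s\,\|v-\beta^*\|
\]
with probability $1-o(1)$. Thus Theorem \ref{thm:decomp} applies with $R\lesssim\sqrt{k/n}$ and $w_L\le3\sqrt k$. With probability $1-o(1)$ we obtain
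\begin{equation}\label{sparserem}
\frac1{|J|}\sum_{j\in J}|\Delta_j|\le\frac{Ck}{\sqrt{n\min\{|J|,L\}}}\qquad\text{for all nonempty }J.
\end{equation}
Together with \eqref{markov} and $\max_j\hat\tau_j\le C$, this shows that $\hat\beta^d$ is $(m,h)$-accurate for $h=C\{n^{-1/2}+k/(n\sqrt L)\}$. The LASSO has at most $\|v-\beta^*\|^2/h^2$ errors larger than $h$, so it is $(m,h)$-accurate for $h=C\sqrt{k/(nm)}$. With Section \ref{sec:time}, this proves (a).

In (b) we have $k^2/n=o(s)$, so $k=o(n)$. The coordinate vectors belong to both $\cU_L$ and $T$. Hence the constraint gives $(\hat M\hat\Sigma)_{jj}=1+o(1)$, uniformly in $j$. By the Cauchy--Schwarz inequality $(\hat M\hat\Sigma)_{jj}^2\le\hat\tau_j^2\hat\Sigma_{jj}$, and $\max_j\hat\Sigma_{jj}\le3$ with probability $1-o(1)$. So $\min_j\hat\tau_j\ge1/2$ on an event of probability $1-o(1)$ determined by $X$. On this event $G_j/(\sigma\hat\tau_j)$ is conditionally standard normal. Now apply \eqref{markov} with $\delta=Ck/\sqrt{nL}=o(1)$ and $t=\sqrt\delta$.
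\end{proof}

\section{Proofs from Section \ref{sec:pc}}

In this section $n,p,s,m$ are as in Theorem \ref{thm:pc}, so that $\log s\asymp\log n\asymp\log p$ and $n\le s^2$. Put
\[
\mu_0=(54\log p)^{-1/2},\qquad Q=\lceil32\log p\rceil,\qquad \mu=\mu_0/\sqrt Q\asymp1/\log p,\qquad r^2=\frac{\eta^2}{256}\,\frac kn .
\]
A binary matrix is called \emph{null} if its entries are independent fair coins. It is \emph{planted on $I_1\times I_2$} if it equals one on $I_1\times I_2$ and its other entries are independent fair coins.

\subsection{Correlating the Response with an Unknown Set}

For $\nu\in\RR^n$, let $\Lambda(z)=\exp(\langle\nu,z\rangle-\|\nu\|^2/2)$ be the likelihood ratio of $N(\nu,I)$ to $N(0,I)$.

\begin{lemma}\label{lem:mark}
Let $p/2\le p_2\le p$, $s_0\le n_2\le p^{1-3\eta/2}$ and $\|\nu\|^2\le\eta^2\log p/8$. Draw a standard Gaussian matrix $W\in\RR^{n\times p_2}$. Mark its columns $W_j$ independently, with probabilities $\min\{1,p^{-\eta}\Lambda(W_j)\}$. Let $\iota$ be a uniformly random injection from $[n_2]$ into the set of marked indices, or into $[p_2]$ if fewer than $n_2$ are marked.

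Let $S$ be a uniformly random subset of $[p_2]$ of size $s_0$, and let $W'$ be an independent standard Gaussian matrix. Then for every $I_2\subset[n_2]$ of size $s_0$, the total variation distance between the laws of
\[
\big(W,\ \iota(I_2)\big)\qquad\text{and}\qquad\big(W'+\nu\one_S\T,\ S\big)
\]
is $o(1)$, uniformly in $\nu$ and $I_2$.
\end{lemma}

\begin{proof}
Under $N(\nu,I)$ we have $\log\Lambda\sim N(\|\nu\|^2/2,\|\nu\|^2)$. So the event $\{\Lambda>p^\eta\}$ has probability at most $\exp\{-\eta^2\log^2p/(8\|\nu\|^2)\}\le1/p$. It follows that the probability $\pi$ of marking a column lies between $(1-1/p)p^{-\eta}$ and $p^{-\eta}$.

Let $F_1$ and $F_0$ be the conditional laws of a marked and an unmarked column. On $\{\Lambda\le p^\eta\}$, the density of $F_1$ is $p^{-\eta}/\pi\ge1$ times that of $N(\nu,I)$. Hence $F_1$ is within $1/p$ of $N(\nu,I)$ in total variation.

Consider a second experiment. Draw $S$ uniformly and mark all of its elements. Mark every other index independently with probability $\pi$. Then draw the columns independently from $F_1$ or $F_0$ according to the marks. Given $S$, the columns are independent, with law $F_1$ on $S$ and law $N(0,I)$ elsewhere. This experiment is therefore within $s_0/p$ of the target law.

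Now condition both experiments on having exactly $x\ge n_2$ marks. In each of them the marked set is uniform, the distinguished set ($\iota(I_2)$ or $S$) is a uniform subset of it, and the columns are drawn according to the marks. So the two conditional laws coincide, and it remains to compare the numbers of marks.

Let $B\sim\Bin(p_2-s_0,\pi)$. The two numbers are distributed as $B+B'$ and $B+s_0$, where $B'\in[0,s_0]$ is independent of $B$. A unimodal law on the integers differs in total variation from its unit shift by its largest atom. For $B$ this atom is $O((p\pi)^{-1/2})$. The distance between the two numbers of marks is thus $O(s_0/\sqrt{p\pi})=O(p^{-\eta/2})$. Finally, $\PP(B<n_2)=o(1)$, because $\EE B\asymp p^{1-\eta}\gg n_2$.
\end{proof}

\subsection{From a Binary Matrix to a Regression Sample}

\begin{proposition}\label{prop:red}
Let $m_1$ be an integer with $1\le m_1\le\min\{m_0,\lceil n/(s\mu^2)\rceil\}$, and put $\ell=\lceil m_0/m_1\rceil$. Suppose that $n\ell\le p/2$ and $s_0\le n_2\le p^{1-3\eta/2}$. There is a constant $c=c(\eta)>0$ with the following property. If a polynomial time estimator is $(m,h)$-accurate with
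\begin{equation}\label{hsmall}
h\le\frac{c\,s}{n\sqrt{\ell\log p}},
\end{equation}
then there is a polynomial time test for binary $n\times n_2$ matrices which rejects a null matrix with probability $o(1)$, and rejects a matrix planted on $I_1\times I_2$ with probability $1-o(1)$, uniformly over $|I_1|\ge m_1$ and $|I_2|\ge s_0$.
\end{proposition}

\begin{proof}
We may assume that the estimator is symmetrized.

\emph{Step 1: Gaussian entries.} Let $\varphi$ be the $N(0,1)$ density. Let $f_1$ be the density of $N(\mu_0,1)$ conditioned on the set $\{x:\varphi(x-\mu_0)\le\frac32\varphi(x)\}$. For large $p$, the complement of this set has $N(\mu_0,1)$-probability at most $1-\Phi(1/(3\mu_0))\le p^{-3}$. Hence $f_1\le2\varphi$, and $f_0=2\varphi-f_1$ is a density. Both can be sampled by rejection from $\varphi$.

Independently replace each one in the matrix by a draw from $f_1$, and each zero by a draw from $f_0$. A fair coin becomes exactly $N(0,1)$. Thus a null matrix becomes standard Gaussian. Up to a total variation error of $nn_2p^{-3}=o(1)$, a planted matrix becomes $\mu_0\one_{I_1}\one_{I_2}\T$ plus a standard Gaussian matrix. From now on we assume that it has exactly this law.

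\emph{Step 2: corners and copies.} For each pair $(i',j')\in[n]\times[n_2]$, keep the upper left $i'\times j'$ corner and replace the other entries by fresh $N(0,1)$ variables. In the planted case, some corner contains exactly $m_1$ planted rows and $s_0$ planted columns. We call it the \emph{right} corner, and now write $I_1$ and $I_2$ for these rows and columns.

Let $A^0$ be the matrix obtained from a given corner. Draw independent standard Gaussian matrices $\Gamma_1,\dots,\Gamma_Q$ with average $\bar\Gamma$, and form the $Q$ matrices $A^0/\sqrt Q+\Gamma_t-\bar\Gamma$. They are jointly Gaussian with identity covariance, and hence independent. Their mean is zero in the null case, and $\mu\one_{I_1}\one_{I_2}\T$ for the right corner in the planted case.

\emph{Step 3: a regression sample.} We transform each copy $A$ as follows, using fresh randomness each time.
\begin{enumerate}
\item[(i)] Draw $Y\sim N(0,I_n)$ and a standard Gaussian matrix $D\in\RR^{n\times n\ell}$, with columns indexed by $[n]\times[\ell]$. Let $B\in\RR^{n\times n}$ have columns $B_i=(3\sqrt{n\ell})^{-1}\sum_{t\le\ell}D_{(i,t)}$. If $\|B\|_{\rm op}>1$, reset $B$ to zero.
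\item[(ii)] Put $F=BA+(I-BB\T)^{1/2}\Gamma$, where $\Gamma\in\RR^{n\times n_2}$ is standard Gaussian.
\item[(iii)] Generate $(W,\iota)$ as in Lemma \ref{lem:mark}, with $p_2=p-n\ell$ and $\nu=r\sqrt{2/s_0}\,Y$.
\item[(iv)] Let $\tilde F\in\RR^{n\times p_2}$ have the column $F_j$ at position $\iota(j)$ for each $j\in[n_2]$, and fresh standard Gaussian columns elsewhere. Output $Y$ and $X=(D,Z)$, where $Z=(\tilde F+W)/\sqrt2$.
\end{enumerate}

Suppose first that $A$ is standard Gaussian. Conditionally on $(D,Y,W,\iota)$, the matrix $\tilde F$ is then standard Gaussian. Since $D$, $Y$ and $W$ are independent and standard Gaussian, the output has exactly the law $P_0$.

Suppose next that $A$ comes from the right corner. Put $J=I_1\times[\ell]$, $a=\one_J/\sqrt{|J|}$ and
\[
\rho^2=\frac{\mu^2m_1s_0}{18n}.
\]
We have $m_0\le|J|=m_1\ell<2m_0$. Also $\rho\le1/6$, because $m_1\le2n/(s\mu^2)$ and $s_0\le s/4$, and clearly $r\le1/6$.

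Before any reset, $3\sqrt nB$ is an $n\times n$ standard Gaussian matrix. So with probability $1-o(1)$, there is no reset and $\|Y\|^2\le2n$. Condition on such a pair $(D,Y)$. Then $\|\nu\|^2\le4nr^2/s_0\le\eta^2\log p/8$, and
\[
\mu B\one_{I_1}=\frac{\mu\sqrt{m_1}}{3\sqrt n}\,Da=\rho\sqrt{2/s_0}\,Da .
\]
Given also $(W,\iota)$, the matrix $\tilde F$ is therefore $\rho\sqrt{2/s_0}\,Da\,\one_{\iota(I_2)}\T$ plus a standard Gaussian matrix. This conditional law depends on $(W,\iota)$ only through $\iota(I_2)$. By Lemma \ref{lem:mark}, up to a total variation error $o(1)$, we may thus write
\[
Z=(\rho Da+rY)\,b\T+\Gamma',\qquad b=\one_S/\sqrt{s_0},
\]
where $S$ is uniform, $\Gamma'$ is standard Gaussian, and $S$, $\Gamma'$ and $(D,Y)$ are independent. Given $S$, the rows of this $(D,Z,Y)$ are independent and Gaussian, with the covariance of $P(J,S,\rho,r,\rho^2+r^2)$. Hence the output is within $o(1)$ of a mixture of these laws over $S$.

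\emph{Step 4: the test.} Run the estimator on every sample. Reject if, for some corner and some $i\in[n]$, the event $\{|\hat\beta_{(i,1)}|>h\}$ occurs for more than $0.35\,Q$ of the $Q$ copies.

In the null case, for a given corner and index, these $Q$ events are independent. Each has probability at most $0.1$ by Lemma \ref{lem:test}. By Hoeffding's inequality and a union bound, the test rejects with probability at most $n^2n_2\,e^{-Q/8}\le1/p$.

In the planted case,
\[
\frac{\rho r}{\sqrt{|J|}}=r\mu\sqrt{\frac{s_0}{18n\ell}}\ \ge\ \frac{c'\eta\,s}{n\sqrt{\ell\log p}}
\]
for an absolute constant $c'>0$. So Lemma \ref{lem:test} applies if the constant in \eqref{hsmall} is small enough. For the right corner and any $i\in I_1$, the $Q$ events are independent and have probability at least $0.6-o(1)$. The test therefore rejects with probability $1-o(1)$. It makes $nn_2Q$ calls to the estimator, and all other steps take polynomial time.
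\end{proof}

\subsection{Enriching the Clique}

If we take $n$ arbitrary vertices as the rows of a matrix, about $n\kappa/N$ of them belong to the clique. When $s\lesssim\kappa=o(\sqrt N)$, this is $o(n/s)$. The next lemma raises the count to order $n\log^2p/s$, which is what Proposition \ref{prop:red} can use.

\begin{lemma}\label{lem:enrich}
Let $N=s^2\lceil\log s\rceil$, $\kappa=\lceil\sqrt N/(\log N)^{1/4}\rceil$, $n_2=\lfloor N/3\rfloor$ and $m_1=\min\{m_0,\lceil n/(s\mu^2)\rceil\}$. There is a randomized polynomial time map from graphs on $N$ vertices to binary $n\times n_2$ matrices with the following properties. Without a clique, the output is null. With a clique of size $\kappa$, the output is a mixture of planted matrices, and $|I_1|\ge m_1$, $|I_2|\ge s_0$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Put $t=\lceil\log_2(N/n)\rceil$. Since $N\ge n^{1+2\epsilon}$, we have $t\asymp\log n$. Fix disjoint sets of vertices $V_1,V_2,H_1,\dots,H_t$, where $|V_1|=|V_2|=n_2$ and the sets $H_l$ have a common odd size $g\in[N/(4t),N/(3t)]$. Keep a vertex of $V_1$ if it is adjacent to a majority of every $H_l$. Output the adjacency matrix between the first $n$ kept vertices and $V_2$. If fewer than $n$ vertices are kept, add rows of fair coins.

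The selection does not look at edges between $V_1$ and $V_2$. So the output is null if there is no clique. Otherwise it is planted, conditionally on the clique and on the selection. It remains to count the planted rows and columns.

By Chebyshev's inequality for hypergeometric variables, with probability $1-O(t^2/\kappa)$ the clique has at least $\kappa/4$ vertices in each of $V_1$ and $V_2$, and at least $u=\lfloor\kappa/(5t)\rfloor$ vertices in each $H_l$. Condition on such a clique. Since $\kappa/s\to\infty$, we have $|I_2|\ge s_0$. The vertices of $V_1$ are now kept independently of each other.

A vertex outside the clique is kept with probability $2^{-t}\in[n/(2N),n/N]$. Hence, with probability $1-o(1)$, at most $n/2$ such vertices are kept.

Let $\Xi$ be a sum of $g-u$ independent random signs. A vertex of the clique is adjacent to a majority of $H_l$ with probability at least
\[
\PP(\Xi>-u)=\tfrac12+\tfrac12\PP(|\Xi|<u)\ge\tfrac12\big(1+cu/\sqrt g\big).
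\]
The last step is the Berry--Esseen theorem, together with $u\to\infty$ and $u/\sqrt g\asymp(\log n)^{-3/4}$. The $t$ majorities are independent, so the expected number of kept clique vertices is at least
\[
\frac\kappa4\cdot\frac n{2N}\cdot\big(1+cu/\sqrt g\big)^t\ \ge\ \frac{n}{8s\lceil\log s\rceil}\,\exp\big\{c(\log n)^{1/4}\big\}.
\]
The exponential factor exceeds every power of $\log n$, whereas $m_1\lesssim n\log^2p/s$. The number of kept clique vertices is binomial, so it is at least $m_1$ with probability $1-o(1)$. Since $m_1\le n/2$ and at most $n/2$ other vertices are kept, at least $m_1$ of the first $n$ kept vertices belong to the clique.
\end{proof}

\subsection{The Main Theorem and Its Consequences}

\begin{proof}[Proof of Theorem \ref{thm:pc}]
(a) Take $N,\kappa,n_2,m_1$ as in Lemma \ref{lem:enrich}. Then
\[
\ell=\lceil m_0/m_1\rceil\le1+ms\mu^2/n .
\]
For large $n$ this gives $n\ell\le n+s^2\le p/2$. Also $n_2\le N\le p^{1-3\eta/2}$. Suppose that \eqref{hsmall} holds for infinitely many $n$. Composing Lemma \ref{lem:enrich} with Proposition \ref{prop:red} gives a test for a clique of size $\kappa=o(\sqrt N)$, whose errors tend to zero along these values. It runs in time polynomial in $N$, because $p\le n^A\le N^A$. This contradicts Conjecture \ref{conj}. Hence for all large $n$, using $\mu\asymp1/\log p$,
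\[
h>\frac{c\,s}{n\sqrt{\ell\log p}}\ \gtrsim\ \frac{s}{n\sqrt{\log p}}\min\bigg\{1,\sqrt{\frac{n\log^2p}{ms}}\bigg\},
\]
which is the claim.

(b) Fix $0<\delta<\min\{\epsilon,\eta/2\}$, and take $\kappa=s$ and $N=\lceil s^{2+\delta}\rceil$. Use the first $n$ vertices as rows, and the remaining $n_2=N-n\le p^{1-3\eta/2}$ vertices as columns. The expected number of planted rows is $(1+o(1))ns^{-1-\delta}$, which tends to infinity. So with probability $1-o(1)$ there are at least $m_1=\min\{m_0,\lfloor ns^{-1-\delta}/2\rfloor\}$ planted rows and at least $s_0$ planted columns. Now $\ell\le1+4ms^{1+\delta}/n$, and again $n\ell\le p/2$. As in (a), inequality \eqref{hsmall} must fail for all large $n$. This gives $h\ge n^{-\delta}\min\{s/n,\sqrt{s/(nm)}\}$ for large $n$, and $\delta$ was arbitrarily small.
\end{proof}

Corollary \ref{cor:gap} follows from Theorem \ref{thm:sparse}(b) with $L=s$ and Theorem \ref{thm:pc}(a) with $m=s$.

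\begin{proof}[Proof of Remark \ref{rem:support}]
When $m=s$, Lemma \ref{lem:test} and the proof of Theorem \ref{thm:minimax} only need accuracy on sets of size $s$ that contain the support of $\beta^*$. Given such a set, fill its zero coefficients with a number tending to zero. The set becomes the exact support, and for fixed $n$ the laws converge in total variation. So accuracy $h>0$ on exact supports implies accuracy $2h$ on all the sets that we need.
\end{proof}

\begin{proof}[Proof of Remark \ref{rem:ball}]
By \eqref{masked}, all laws $P(J,S,\rho,r,\rho^2+r^2)$ in the proof of Proposition \ref{prop:red} have the same value $R_n$ of $\|\beta^*\|_1$, and $R_n\le2r\sqrt{s_0}$. Only the null case has to be revisited. Put $r'=R_n/\sqrt{s_0}$. The laws $P(J,S,0,r',0)$ also have $\|\beta^*\|_1=R_n$, and they do not depend on $J$. Under each of them, a symmetrized accurate estimator has $\PP(|\hat\beta_j|>h)\le0.1$ for all $j\notin S$.

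Mix these laws over a uniform set $S$ among the last $p_2$ columns. Since $r'^2\le\eta k/(32n)$, the bounds \eqref{norm}--\eqref{hyper} below, with $\rho=0$ and $\theta=1$, show that the mixture is within $o(1)$ of $P_0$ in total variation. Thus under $P_0$ we have $\PP(|\hat\beta_j|>h)\le0.1+o(1)$ for the columns of $D$. This is enough for Step 4.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lq}]
A vector of $\ell_q$ norm at most $\delta$ has at most $m/20$ entries larger than $h=\delta(20/m)^{1/q}$ in absolute value. So the estimator is $(m,h)$-accurate. Theorem \ref{thm:pc}(a) with $m=\lceil n/s\rceil$ gives $h\gtrsim s/(n\sqrt{\log p})$, and the lower bound follows.

For the polynomial time upper bound take $L=1$. By \eqref{sparserem} and a Gaussian maximal inequality, $\|\hat\beta^d-\beta^*\|_\infty\le Ck/n$ with probability $1-o(1)$; here we used $s\ge\sqrt n$. Project the LASSO onto the cube of radius $Ck/n$ around $\hat\beta^d$. The cube contains $\beta^*$, so the error $e$ of the projection satisfies $\|e\|\lesssim\sqrt{k/n}$ and $\|e\|_\infty\lesssim k/n$. Now use $\|e\|_q\le\|e\|^{2/q}\|e\|_\infty^{1-2/q}$.

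For the last claim take $L=s$, and keep the $s$ largest entries of $\hat\beta^d$. Let $J$ be the union of their positions and the support of $\beta^*$. The result is a best $s$-term approximation of $\hat\beta^d_J$, so its $\ell_q$ error is at most $2\|(\hat\beta^d-\beta^*)_J\|_q$. The Gaussian part contributes $O(s^{1/q}\sqrt{\log p/n})$. By \eqref{sparserem}, the $j$th largest entry of $|\Delta|/\sqrt n$ is $O(k/(n\sqrt j))$ for $j\le2s$. Since $q>2$, the remainder contributes $O(k/n)$.
\end{proof}

\section{Proofs from Section \ref{sec:lowdeg}}

\begin{proof}[Proof of Theorem \ref{thm:lowdeg}]
Let $p_1=\lfloor p/2\rfloor$. Draw $J$ uniformly among the subsets of $[p_1]$ of size $m_0$ that contain the index $1$. Independently, draw $S$ uniformly among the subsets of $[p]\setminus[p_1]$ of size $s_0$. Let $\bar P$ be the resulting mixture of the laws $P(J,S,\rho,r,0)$, where in this proof
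\[
r^2=\frac\eta{32}\,\frac kn,\qquad \rho^2=\frac\eta{32}\min\Big\{1,\frac{m_0k}{nL}\Big\}.
\]
Then $\rho,r\le1/6$ and $\rho r/\sqrt{m_0}\ge\eta\,\psi(m,L)/32$. By Lemma \ref{lem:test}, the test $\{|\hat\beta_1|>h\}$ has error probabilities at most $1/10$ and $2/5$. This proves (a).

For (b), let $\mathsf h_d$ be the orthonormal Hermite polynomials, and put $\lambda=(\rho^2+r^2)^{1/2}$. One observation from $P(J,S,\rho,r,0)$ differs from a standard Gaussian vector only through the correlation $\lambda$ between $(\rho a\T X_i+rY_i)/\lambda$ and $b\T X_i$. By Mehler's formula its likelihood ratio is
\[
\sum_{d\ge0}\lambda^d\,\mathsf h_d\big((\rho a\T X_i+rY_i)/\lambda\big)\,\mathsf h_d(b\T X_i).
\]
The $d$th term lies in the Wiener chaos of order $2d$. Let $(J',S')$ be an independent copy of $(J,S)$, and put $U=|J\cap J'|$ and $V=|S\cap S'|$. The inner product in $L^2(P_0)$ of the $d$th terms for the two copies is $x^d$, where
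\[
x=\Big(\frac{\rho^2U}{m_0}+r^2\Big)\frac V{s_0}\in[0,1/2].
\]
Multiply over the $n$ observations and average over the prior. The projection $\mathcal L_{\bar d}$ of $d\bar P/dP_0$ onto the polynomials of degree at most $2\bar d$ then satisfies
\begin{equation}\label{norm}
\|\mathcal L_{\bar d}\|^2_{L^2(P_0)}=\EE\sum_{d=0}^{\bar d}\binom{n+d-1}{d}x^d .
\end{equation}

Since $s_0\ge s/8$, we have $nx\le\frac\eta4(1+U/L)V\log p$. Put $\theta=\min\{1,L/U\}$, so that $\theta(1+U/L)\le2$. Then
\begin{equation}\label{trunc}
\sum_{d=0}^{\bar d}\binom{n+d-1}{d}x^d\le\theta^{-\bar d}(1-\theta x)^{-n}\le\theta^{-\bar d}e^{2n\theta x}\le\theta^{-\bar d}p^{\eta V}.
\end{equation}
Take $\bar d=\lfloor\eta L\log p\rfloor$. The inequality $\log y\le y-1$ gives $\theta^{-\bar d}\le p^{\eta(U-L)_+}\le p^{\eta(U-1)}$.

The variables $U-1$ and $V$ are independent and hypergeometric. Their moment generating functions are at most those of the corresponding binomial variables \cite[Theorem 4]{Hoe}. Therefore
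\begin{equation}\label{hyper}
\max\big\{\EE\,p^{\eta(U-1)},\ \EE\,p^{\eta V}\big\}\le\exp\big(Cs^2p^{\eta-1}\big)\le1+Cp^{-\eta}.
\end{equation}
It follows that $\|\mathcal L_{\bar d}-1\|^2_{L^2(P_0)}\le Cp^{-\eta}$. For a polynomial $f$ of degree at most $2\bar d$,
\[
\EE_{\bar P}f-\EE_{P_0}f=\big\langle\mathcal L_{\bar d}-1,\ f-\EE_{P_0}f\big\rangle_{L^2(P_0)},
\]
and the Cauchy--Schwarz inequality gives the claim. If $L=m$, then $U\le m_0\le L$ and $\theta=1$. In this case the same bounds hold with $\bar d=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimax}]
Since $k\le n$, we have $\psi(m,m)=k/(n\sqrt m)$. The upper bound is Theorem \ref{thm:sparse}(a) with $L=m$.

By Theorem \ref{thm:lowdeg}(b) with $L=m$, the total variation distance between $\bar P$ and $P_0$ tends to zero. So the test in Theorem \ref{thm:lowdeg}(a) cannot exist, and $h^*(m)\gtrsim k/(n\sqrt m)$.

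It remains to rule out $h=1/(3\sqrt n)$. Let $\Sigma=I$ and $\sigma=1$. Draw $\beta_1^*,\dots,\beta^*_m$ independently and uniformly from $\{0,3h\}$, and set the other coefficients to zero. Two such vectors which differ only at $j$ give laws with Kullback--Leibler divergence $9nh^2/2=1/2$. By Pinsker's inequality their total variation distance is at most $1/2$. No estimate is within $h$ of both $0$ and $3h$, so the two probabilities of $\{|\hat\beta_j-\beta_j^*|>h\}$ sum to at least $1/2$. Averaging over the prior and over $j\in[m]$ gives a noncoverage probability of at least $1/4>1/10$. Hence $h^*(m)\ge1/(3\sqrt n)$.
\end{proof}

\end{document}
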